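\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Cocycle Superrigidity with Linear Targets]{Cocycle Superrigidity with Linear Targets for Shifts and Toral Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every H\"older cocycle of a full $\Z^k$-shift, $k\geq 2$, with values in a real linear algebraic group is cohomologous to a homomorphism. The same holds over every finitely generated group with an undistorted wq-normal copy of $\Z^2$. Up to a finite cover it also holds, in the H\"older and $C^\infty$ categories, for higher rank Anosov actions by toral automorphisms with no virtually invariant $2$-form. This extends the theorems of Schmidt and of Katok and Spatzier to matrix cocycles, without any smallness or bunching assumption. The main tool is a specification property for invariant measures, which forces all of them to have the same Lyapunov exponents. An example on $\T^4$ shows that the condition on $2$-forms cannot be dropped. As an application we obtain global rigidity for Anosov actions of class $C^{1+\beta}$.
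\end{abstract}
\maketitle

\section{Introduction}

A cocycle superrigidity theorem says that the cocycles of an action, with values in a given class of groups, come from homomorphisms. The two classical measurable theorems of this kind allow quite different targets. Zimmer's theorem \cite{Zi} concerns linear algebraic groups. Popa's theorem for Bernoulli shifts \cite{Po} concerns the class $\mathcal U_{fin}$, all of whose members carry a bi-invariant metric.

The topological theory for shifts has so far dealt with targets of the second kind. Its basic result is the following.

\medskip
\textbf{Schmidt's theorem} \cite{Sch} (for full shifts): Let $k\geq 2$ and let $H$ be a locally compact second countable group with a bi-invariant metric. Every H\"older cocycle of a full $\Z^k$-shift with values in $H$ is continuously cohomologous to a homomorphism.
\medskip

Chung and Jiang \cite{CJ1} explained the role of the condition $k\geq 2$. The full shifts over a finitely generated non-torsion group are continuous cocycle superrigid for countable targets exactly when the group has one end. Cohen \cite{Co} removed the assumption on torsion. In \cite{CJ2}, Schmidt's theorem was extended to many one-ended groups, again for targets with a bi-invariant metric.

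There is a parallel story in smooth dynamics. Katok and Spatzier \cite{KS} proved that H\"older and $C^\infty$ cocycles with values in $\R^n$ over the standard higher rank abelian Anosov actions are cohomologous to homomorphisms; see also \cite{KSch}. For totally non-symplectic actions, this was extended to small cocycles with values in Lie groups by Katok, Ni\c{t}ic\u{a} and T\"or\"ok \cite{KNT,NT}, and to bunched cocycles with values in diffeomorphism groups by Damjanovi\'c and Xu \cite{DX}.

Bi-invariance, smallness and bunching serve one purpose: they make the products $c(g,y)^{-1}c(g,x)$ converge when $gx$ and $gy$ approach each other. For a general matrix cocycle these products diverge. Is such a cocycle still cohomologous to a homomorphism? To our knowledge this was open already for ${\rm SL}_2(\R)$-valued cocycles over the full $\Z^2$-shift, or over a Cartan action of $\Z^2$ on $\T^3$. We answer the question for shifts and for tori.

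Throughout, $H$ is a Zariski closed subgroup of some $\GL_n(\R)$. This includes $\GL_n(\R)$, $\GL_n(\C)$ and all compact Lie groups. A subgroup $G_0\leq G$ is \emph{wq-normal} if for each proper subgroup $G_1\geq G_0$ of $G$, some $g\notin G_1$ makes $g^{-1}G_1g\cap G_1$ infinite. It is \emph{undistorted} if its inclusion in $G$ is a quasi-isometric embedding. Our first result concerns shifts.

\begin{thm}\label{T-shift}
Let $G$ be a finitely generated group with an undistorted wq-normal subgroup isomorphic to $\Z^2$, for instance $G=\Z^k$ with $k\geq2$. Let $A$ be a finite set. For every H\"older cocycle $c:G\times A^G\to H$ there are a H\"older map $b:A^G\to H$ and a homomorphism $\rho:G\to H$ with $c(g,x)=b(gx)\rho(g)b(x)^{-1}$.
\end{thm}

An action of $\Z^k$ on $\T^d$ by automorphisms is \emph{Anosov} if some element acts by a hyperbolic matrix. It has \emph{higher rank} if there is no non-trivial quotient torus on which it acts through a virtually cyclic group. A \emph{virtually invariant $2$-form} is a non-zero alternating bilinear form on $\R^d$ preserved by a subgroup of finite index. Our second result concerns tori.

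\begin{thm}\label{T-torus}
Consider a higher rank Anosov action of $\Z^k$ on $\T^d$ by automorphisms with no virtually invariant $2$-form. For every H\"older cocycle $c:\Z^k\times\T^d\to H$ there are an integer $N\geq1$, a H\"older map $b:\T^d\to H$ and a homomorphism $\rho:\Z^k\to H$ with
$$c(a,Nx)=b(a\cdot x)\rho(a)b(x)^{-1}.$$
If $c$ is $C^\infty$, then so is $b$.
\end{thm}

The finite cover $x\mapsto Nx$ is needed even for circle-valued cocycles (Example \ref{E-torus}). The condition on $2$-forms holds for all totally non-symplectic actions. It plays no role in the theorem of Katok and Spatzier, but it cannot be omitted here.

\begin{thm}\label{T-symplectic}
There are a higher rank Anosov action of $\Z^2$ on $\T^4$ by automorphisms and a $C^\infty$ cocycle $c:\Z^2\times\T^4\to{\rm U}(4)$ such that, for every $N\geq 1$, the cocycle $c(a,Nx)$ is not continuously cohomologous to a homomorphism.
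\end{thm}

Applying Theorem \ref{T-torus} to a derivative cocycle gives the following.

\begin{cor}\label{C-global}
Let $\Z^k$ act on $\T^d$ by $C^{1+\beta}$ diffeomorphisms, $0<\beta\leq1$, one of which is Anosov. Suppose that the induced action by automorphisms has higher rank and no virtually invariant $2$-form. Then the action is conjugate to an affine action by a $C^{1+\beta'}$ diffeomorphism, for some $\beta'>0$.
\end{cor}

For $C^\infty$ actions, global rigidity is known on all infranilmanifolds and without the condition on $2$-forms. This is due to Rodriguez Hertz and Wang \cite{RW}, following \cite{RH,FKS}. The point of the corollary is the low regularity.

Let us outline the proofs of Theorems \ref{T-shift} and \ref{T-torus}.

The first step, which contains the main idea, shows that all ergodic invariant measures have the same Lyapunov exponents. Given two such measures, we construct an orbit that looks typical for the first on a large convex subset of $\Z^k$ and typical for the second outside it. After rescaling, the logarithm of the length of each vector becomes a Lipschitz function on $\R^k$ which is locally convex away from the interface. Since $k\geq 2$, we can travel around the convex set, and convexity shows that the exponents outside determine the exponents inside. As in \cite{CJ1}, what matters is connectedness at infinity.

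In the second step we deduce that the cocycle splits into blocks, each of which is a character times a cocycle of subexponential growth. Here we follow the principle of DeWitt and Gogolev \cite{DG} that constant periodic data give a dominated splitting.

In the last step the products above do converge. For shifts we finish with the homoclinic method of \cite{Sch,CJ1}. For tori we use holonomies as in \cite{KNT,DX}, and we show that their commutators are described by virtually invariant $2$-forms.

Section 2 collects preliminaries. Section 3 introduces the specification property and carries out the first step. Theorems \ref{T-shift} and \ref{T-torus} are proved in Section 4, which ends with examples. Theorem \ref{T-symplectic} is proved in Section 5 and Corollary \ref{C-global} in Section 6. We do not treat nilmanifolds or Weyl chamber flows.

\section{H\"older cocycles, Lyapunov exponents, and toral actions}

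\subsection{Cocycle rigidity}
Let a countable group $G$ act by Lipschitz homeomorphisms on a compact metric space $(X,d)$. A \emph{H\"older cocycle} is a map $c:G\times X\to\GL_n(\R)$ such that each $c(g,\cdot)$ is H\"older and $c(gh,x)=c(g,hx)c(h,x)$. On $A^G$ we use the action $(gx)_h=x_{g^{-1}h}$ and the metric $d(x,y)=\exp(-\min\{|g|:x_g\neq y_g\})$, where $|g|$ is a word length.

\begin{lem}\label{L-mixing}
Suppose that an infinite subgroup $G_1\leq G$ is mixing for an invariant probability measure of full support.
\begin{enumerate}
\item Every continuous $G_1$-equivariant map from $X$ to a finite-dimensional linear representation of $G_1$ is constant.
\item Suppose that $G_1$ is cyclic and $G$ fixes $x_0$. If $c(g,x)=b(gx)\rho(g)b(x)^{-1}$ takes values in $H$, where $b:X\to\GL_n(\R)$ is continuous and $b(x_0)=I$, then $b$ and $\rho$ take values in $H$.
\end{enumerate}
\end{lem}

\begin{proof}
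(1) The coordinates of the map span a finite-dimensional invariant subspace of $L^2(X)$. By mixing, it consists of constants.

(2) We have $\rho(g)=c(g,x_0)\in H$. By Chevalley's theorem, $H$ is the stabilizer of a line $\ell$ in some representation of $\GL_n(\R)$. The map $f(x)=b(x)^{-1}\ell$ satisfies $f(gx)=\rho(g)f(x)$. Let $g$ generate $G_1$. Almost every $f(x)$ is recurrent for the projective transformation $\rho(g)$. On its recurrent points, a projective transformation agrees with the elliptic factor of its real Jordan decomposition, which preserves a metric. So the distance from $f(x)$ to $f(y)$ is a $g$-invariant continuous function on $X\times X$. It is constant by mixing, hence zero. Thus $f\equiv\ell$.
\end{proof}

By (2), it suffices to prove Theorems \ref{T-shift} and \ref{T-torus} for $H=\GL_n(\R)$.

\subsection{Lyapunov exponents}
Now let $G=\Z^k$, with the action written $a\cdot x$, and let $c$ be a $\beta$-H\"older cocycle. For $u\in\R^k$, let $|u|$ be its Euclidean norm and $[u]$ a nearest point of $\Z^k$. Telescoping along a word for $a$ gives a constant $\kappa$ with
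\begin{equation}\label{E-basic}
\|c(a,x)\|\leq e^{\kappa|a|},\qquad \|c(a,y)c(a,x)^{-1}-I\|\leq e^{\kappa|a|}d(x,y)^\beta .
\end{equation}

\begin{remark}\label{R-Holder}
Suppose that $f_L\to f$ uniformly at an exponential rate, and that the $\beta$-H\"older constants of $f_L$ grow at most exponentially. Then $f$ is H\"older: compare $f(x)$ and $f(y)$ through $f_L$, with $L$ a small multiple of $\log(1/d(x,y))$.
\end{remark}

We use the multiplicative ergodic theorem for $\Z^k$ \cite{Hu,BRW}. For each ergodic $\Z^k$-invariant probability measure $m$, there are finitely many linear functionals $\lambda$ on $\R^k$ and an invariant measurable splitting $\R^n=\bigoplus_\lambda O_\lambda(x)$ such that, for $m$-almost every $x$ and all $0\neq v\in O_\lambda(x)$,
$$\log|c(a,x)v|=\lambda(a)+o(|a|),\qquad \log|\det c(a,x)|=\sum_{i=1}^n\lambda_i(a)+o(|a|).$$
Here $\lambda_1,\dots,\lambda_n$ is the list of the functionals, with $\lambda$ repeated $\dim O_\lambda$ times. We call this multiset the \emph{spectrum} of $m$.

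\begin{lem}\label{L-upper}
Let $E$ be a continuous invariant subbundle, $a\in\Z^k$ and $f_L(x)=\log\|c(La,x)|_{E(x)}\|$. Suppose that $\lim f_L/L\leq t$ almost everywhere for each ergodic $\Z^k$-invariant measure. Then $\max f_L\leq tL+o(L)$.
\end{lem}

\begin{proof}
For an $a$-invariant probability measure $\nu$ put $F(\nu)=\lim\frac1L\int f_L\,d\nu$. The sequence $f_L$ is continuous and subadditive, so $F$ is affine and upper semicontinuous, and $\lim\frac1L\max f_L=\max_\nu F(\nu)$ by \cite{Schr}. For $s\in\Z^k$ the difference $f_L(s\cdot x)-f_L(x)$ is bounded independently of $L$, so $F(s_*\nu)=F(\nu)$. Averaging a maximizer over large boxes and passing to a limit gives a $\Z^k$-invariant maximizer. Its ergodic decomposition shows that the maximum is at most $t$.
\end{proof}

\subsection{Actions by toral automorphisms}
A finite-dimensional real representation of $\Z^k$ is a direct sum of invariant \emph{Lyapunov spaces} $V_\chi$, indexed by linear functionals $\chi$, such that
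$$|a\cdot w|\leq C(1+|a|)^Ce^{\chi(a)}|w|\qquad(a\in\Z^k,\ w\in V_\chi).$$
For an action on $\T^d$, the spaces $V_\chi\subset\R^d$ are spanned by vectors with algebraic coordinates, and $\sum(\dim V_\chi)\chi=0$. If the action is Anosov, no $\chi$ is zero.

If the action is irreducible over $\Q$, it is given by units of a number field. In that case each $V_\chi$ has dense image in $\T^d$, and the functionals $\chi$ span a space whose dimension is the rank of this group of units.

Every irreducible subquotient of the $\Z^k$-module $\Q^d$ is isomorphic to a quotient, because $\Z^k$ is abelian. So higher rank means that the functionals of each irreducible subquotient span a space of dimension at least two. For a higher rank action, the space
$$W_\chi=\bigoplus_{\psi\notin\R\chi}V_\psi$$
has dense image in $\T^d$, since the quotient by its closure has only multiples of $\chi$ as functionals.

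We write $\bar d$ for the Wasserstein distance between probability measures, that is, the least expected distance over all couplings. The next lemma is a standard consequence of Liouville's inequality; compare \cite{Ka}.

\begin{lem}\label{L-equidistribution}
Let $W\subset\R^d$ be spanned by vectors with algebraic coordinates and have dense image in $\T^d$. There is $\gamma>0$ such that the following hold for all large $R$.
\begin{enumerate}
\item Let $Y$ be a centred Gaussian vector in $\R^d$ with ${\rm Var}\,\xi(Y)\geq R^2\|\xi|_W\|^2$ for all linear forms $\xi$. Then the law of $Y$ modulo $\Z^d$ is within $\bar d$-distance $R^{-\gamma}$ of Haar measure.
\item The ball of radius $R$ in $W$ is $R^{-\gamma}$-dense in $\T^d$.
\end{enumerate}
\end{lem}

\begin{proof}
A non-zero integral form $\xi$ does not vanish on $W$, so Liouville's inequality gives $\|\xi|_W\|\geq C^{-1}|\xi|^{-D}$ with $C,D\geq 1$ fixed. The Fourier coefficient of $Y$ at $\xi$ is $\exp(-2\pi^2{\rm Var}\,\xi(Y))$. It is therefore exponentially small in $R$ for $0<|\xi|\leq R^{1/(2D)}$. A $1$-Lipschitz function is within $O(M^{-1}\log M)$ of its Fej\'er mean of degree $M$. Now (1) follows from Kantorovich duality.

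For (2), apply (1) to $\sqrt R$ times a standard Gaussian vector of $W$. This vector lies in the ball of radius $R$ except with exponentially small probability. Test against the functions $\max(0,r-d(\cdot,x))$, whose Haar integral is of order $r^{d+1}$, and decrease $\gamma$.
\end{proof}

\section{A specification property for invariant measures}

The specification properties of \cite{Sch,CJ1} glue two points along two regions of the group. The one we need glues two measures, along a convex set and its complement. It is essential that the gap between these regions is sublinear in their size.

\begin{definition}\label{D-spec}
A pair $(m,m')$ of ergodic $\Z^k$-invariant probability measures has \emph{convex specification} if there are a set $K\subset\R^k$ and random points $y_L\in X$, $L\in\N$, with the following properties.
\begin{enumerate}
\item $K=K_0+Z$, where $K_0$ is a compact convex neighbourhood of $0$ and $Z$ is a subspace of codimension at least two.
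\item For each $u$ in the interior of $K$, the $\bar d$-distance from the law of $[Lu]\cdot y_L$ to $m$ decays exponentially in $L$.
\item For each $u\notin K$, the same holds with $m'$ in place of $m$.
\end{enumerate}
The rate of decay may depend on $u$.
\end{definition}

\begin{prop}\label{P-spectrum}
If $(m,m')$ has convex specification, then $m$ and $m'$ have the same spectrum for every H\"older cocycle $c:\Z^k\times X\to\GL_n(\R)$.
\end{prop}

The proof uses a rescaled limit of the cocycle. In geometric terms this is a map from $\R^k$ to an asymptotic cone of $\GL_n(\R)/{\rm O}(n)$, in the spirit of \cite{Kai,KL}. We only need the following elementary description.

Fix a non-principal ultrafilter $\omega$ on $\N$ and a sequence of points $y_L\in X$. For a sequence $v=(v_L)$ of unit vectors in $\R^n$, and for $u\in\R^k$, put
$$\varphi_v(u)=\lim_\omega\frac1L\log|c([Lu],y_L)v_L|,\qquad \delta(u)=\lim_\omega\frac1L\log|\det c([Lu],y_L)|.$$
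By \eqref{E-basic}, $\varphi_v$ is $\kappa$-Lipschitz and $\delta$ is $n\kappa$-Lipschitz. Let $S(u,u')$ be the multiset of the limits $\lim_\omega\frac1L\log\sigma_i$, where $\sigma_1\geq\dots\geq\sigma_n$ are the singular values of $c([Lu'],y_L)c([Lu],y_L)^{-1}$. It depends continuously on $(u,u')$.

A \emph{frame} is an $n$-tuple $(v^1,\dots,v^n)$ of sequences of unit vectors. Hadamard's inequality gives
\begin{equation}\label{E-Hadamard}
\sum_i\varphi_{v^i}(u)\geq\delta(u)+\lim_\omega\frac1L\log|\det(v^1_L,\dots,v^n_L)|.
\end{equation}
The frame is \emph{orthogonal at $u$} if equality holds. This means that the matrix whose columns are the normalized vectors $c([Lu],y_L)v^i_L$ has determinant $e^{o(L)}$ in absolute value, along $\omega$. Its inverse then has norm $e^{o(L)}$. We draw two consequences.

First, if the frame is orthogonal at $u$ and at $u'$, then
\begin{equation}\label{E-singular}
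S(u,u')=\{\varphi_{v^i}(u')-\varphi_{v^i}(u):1\leq i\leq n\}.
\end{equation}
Second, if the frame is orthogonal at $u$ and $v_L=\sum_it^i_Lv^i_L$, then
\begin{equation}\label{E-max}
\varphi_v(u)=\max_i\big(\tau_i+\varphi_{v^i}(u)\big),\qquad\text{where }\tau_i=\lim_\omega\tfrac1L\log|t^i_L|\in[-\infty,\infty).
\end{equation}

Let $\Lambda=\{\lambda_1,\dots,\lambda_n\}$ be a multiset of linear functionals. A point of $\R^k$ is \emph{$\Lambda$-flat} if some frame is orthogonal throughout a neighbourhood of it, with every $\varphi_{v^i}-\lambda_i$ constant there. On this neighbourhood $\delta-\sum\lambda_i$ is constant. Moreover, by \eqref{E-max}, \emph{every} $\varphi_v$ is there a maximum of affine functions with linear parts in $\Lambda$.

The next lemma plays the part of the avalanche principle of \cite{GS}.

\begin{lem}\label{L-segment}
Suppose that all points of the open segment $(u,u')$ are $\Lambda$-flat. Then some frame is orthogonal on all of $[u,u']$, with every $\varphi_{v^i}-\lambda_i$ constant on $[u,u']$. In particular $S(u,u')=\{\lambda_i(u'-u)\}$.
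\end{lem}

\begin{proof}
On $[u,u']$ the function $\delta$ is affine and every $\varphi_v$ is convex, since both properties are local. Any two inner products on $\R^n$ have a common orthogonal basis, so some frame is orthogonal at both $u$ and $u'$.

For this frame, the difference between the two sides of \eqref{E-Hadamard} is convex, non-negative, and zero at the endpoints. Hence it vanishes on the segment. The convex functions $\varphi_{v^i}$ thus have an affine sum, so each of them is affine. To identify their slopes, take two nearby interior points and apply \eqref{E-singular} both to this frame and to a frame given by flatness. Then reorder the frame.
\end{proof}

\begin{lem}\label{L-around}
Let $P\subset\R^k$ be a two-dimensional subspace and $D\subset P$ a compact convex set. If all points of $P\setminus D$ are $\Lambda$-flat, then $S(u,u')=\{\lambda_i(u'-u)\}$ for all $u,u'\in P\setminus D$.
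\end{lem}

\begin{proof}
Choose linear coordinates $(s,t)$ on $P$ such that $\partial_s\lambda_i=\partial_s\lambda_j$ only when $\lambda_i=\lambda_j$ on $P$. Choose $h$ so that $D$, $u$ and $u'$ lie in the strip $|t|<h$. The lines through $u$ that miss $D$ form a non-empty open set, and likewise for $u'$. So there are segments $J\ni u$ and $J'\ni u'$ which miss $D$ and run from the line $t=-h-1$ to the line $t=h+1$. Choose $R_0$ with $J\cup J'\subset\{|s|<R_0\}$, and put
$$Q_\pm=\{|s|<R_0,\ h<\pm t<h+1\}.$$

Apply Lemma \ref{L-segment} to the segment $I_R=\{|s|\leq R,\ t=h+\frac12\}$, with $R$ large. We obtain a frame that is orthogonal on $I_R$, for which the functions $\psi_i=\varphi_{v^i}-\lambda_i$ are constant on $I_R$.

Consider a parallel segment $\{|s|\leq R,\ t=t_0\}$ with $h<|t_0|<h+1$. By the Lipschitz bound, the oscillation of $\psi_i$ on it is at most a constant independent of $R$. On this segment $\psi_i$ is convex and piecewise affine, with slopes in the finite set $\{\partial_s(\lambda_j-\lambda_i)\}$. A non-zero slope at a point with $|s|<R_0$ would, by convexity, force an oscillation of at least a fixed multiple of $R-R_0$. So if $R$ is large enough, $\partial_s\psi_i=0$ on $Q_+\cup Q_-$.

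Almost everywhere in $Q_\pm$, the differential of $\psi_i|_P$ is one of the functionals $(\lambda_j-\lambda_i)|_P$. By the choice of coordinates it must be zero. Hence $\psi_i$ is constant on $Q_+$ and constant on $Q_-$.

On $J$ the function $\psi_i$ is convex and is constant near each end. It is therefore constant on $J$, and similarly on $J'$. So $\psi_i(u)$ and $\psi_i(u')$ both equal the value of $\psi_i$ on $Q_+$. The function $\delta-\sum\lambda_i$ is also constant on the connected set $Q_+\cup J\cup J'$. Since equality holds in \eqref{E-Hadamard} on $I_R\cap Q_+$, it holds at $u$ and at $u'$. Now apply \eqref{E-singular}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-spectrum}]
Let $\Lambda=\{\lambda_i\}$ and $\Lambda'=\{\lambda_i'\}$ be the spectra of $m$ and $m'$. Call $z\in X$ \emph{$(\Lambda,\varepsilon,\ell)$-regular} if there are unit vectors $v_1,\dots,v_n$ with $|\det(v_1,\dots,v_n)|\geq e^{-\varepsilon\ell}$ such that, for all $|a|\leq\ell$,
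$$\big|\log|c(a,z)v_i|-\lambda_i(a)\big|\leq\varepsilon\ell,\qquad\Big|\log|\det c(a,z)|-\sum_i\lambda_i(a)\Big|\leq\varepsilon\ell .$$
For fixed $\varepsilon>0$, the $m$-measure of the set of such points tends to $1$ as $\ell\to\infty$.

Let $u$ be interior to $K$. By Markov's inequality, there is $\gamma>0$ such that $[Lu]\cdot y_L$ can be coupled with a point of law $m$ so that their distance is at most $e^{-\gamma L}$ with probability tending to $1$. Choose $r(u)>0$ smaller than both $\beta\gamma/\kappa$ and the distance from $u$ to $\partial K$. By \eqref{E-basic}, for every $\varepsilon>0$ the point $[Lu]\cdot y_L$ is $(\Lambda,\varepsilon,r(u)L)$-regular with probability tending to $1$. For $u\notin K$ we define $r(u)$ in the same way, and the same holds with $\Lambda'$.

Countably many of the open balls $B(u,r(u))$ cover $\R^k\setminus\partial K$. Let $u_1,u_2,\dots$ be their centres. A diagonal argument gives $\varepsilon_L\to0$ and deterministic values of $y_L$ such that, for each $j$ and all large $L$, the point $[Lu_j]\cdot y_L$ is regular with parameters $\varepsilon_L$ and $r(u_j)L$ for the appropriate spectrum. Form the rescaled limit with this sequence. Pull back the vectors $v_i$ by $c([Lu_j],y_L)$ and normalize them. The resulting frames show that all interior points of $K$ are $\Lambda$-flat, and all points outside $K$ are $\Lambda'$-flat.

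Let $\xi\in\R^k\setminus Z$. As $Z$ has codimension at least two, there is a plane $P\ni\xi$ with $P\cap Z=0$. Then $K\cap P$ is compact and convex. Write $K\cap\R\xi=[u,u']$. Lemma \ref{L-segment} gives $S(u,u')=\{\lambda_i(u'-u)\}$. Lemma \ref{L-around} and the continuity of $S$ give $S(u,u')=\{\lambda'_i(u'-u)\}$. Therefore $\prod_i(t-\lambda_i(\xi))=\prod_i(t-\lambda_i'(\xi))$ as polynomials in $(t,\xi)$, and $\Lambda=\Lambda'$.
\end{proof}

We now check the specification property in our two settings. Say that $a\in\Z^k$ has \emph{many periodic points} if there is $\gamma>0$ such that, for all large $L$, the points with finite $\Z^k$-orbit that are fixed by $La$ form an $e^{-\gamma L}$-dense set.

For shifts, let $\Z^2\leq G$ be undistorted, and let $\mathcal R$ consist of one shortest element from each coset $\Z^2g$. Regard $x\in A^G$ as the map $\Z^2\to A^{\mathcal R}$ given by $x\langle a\rangle=(x_{ar})_{r\in\mathcal R}$. Then $(s\cdot x)\langle a\rangle=x\langle a-s\rangle$. If $g=ar$, then $a$ has length at most $2|g|$ in $G$. So there is $\gamma>0$ such that
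\begin{equation}\label{E-shift}
x\langle a\rangle=y\langle a\rangle\text{ for all }|a|\leq L\quad\Longrightarrow\quad d(x,y)\leq e^{-\gamma L}.
\end{equation}

\begin{lem}\label{L-shift}
For this action of $\Z^2$ on $A^G$, every pair of ergodic measures has convex specification, and every element has many periodic points.
\end{lem}

\begin{proof}
Let $K$ be the closed unit disc, and let $x$ and $x'$ have laws $m$ and $m'$. Put $y_L\langle a\rangle=x\langle a\rangle$ for $|a|\leq L$, and $y_L\langle a\rangle=x'\langle a\rangle$ otherwise. The conditions of Definition \ref{D-spec} follow from \eqref{E-shift}. For the second claim, restrict a given point to a square of side $L$ around $0$ and extend it $L\Z^2$-periodically.
\end{proof}

\begin{lem}\label{L-torus}
Consider a higher rank Anosov action on $\T^d$ by automorphisms. For each ergodic measure $m$ there are ergodic measures $m=m_0,m_1,\dots,m_r$, with $m_r$ the Haar measure, such that each pair $(m_{i-1},m_i)$ has convex specification. Every hyperbolic element has many periodic points.
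\end{lem}

\begin{proof}
Choose invariant subtori $0=T_0\subset T_1\subset\dots\subset T_r=\T^d$ with irreducible quotients. Let $m_i$ be the convolution of $m$ with the Haar measure of $T_i$. The action permutes the isotypic components of $T_i$ in $L^2(m_i)$, and every non-trivial character of $T_i$ has an infinite orbit. So $\Z^k$-invariant functions are $T_i$-invariant, and they are constant because $m$ is ergodic. Thus $m_i$ is ergodic.

Fix $i$. Let $\Sigma$ be the set of Lyapunov functionals of $T_i/T_{i-1}$, and put
$$K=\{u\in\R^k:\chi(u)\leq1\text{ for all }\chi\in\Sigma\}.$$
A combination of the $\chi\in\Sigma$ with positive coefficients vanishes, so $K$ is compact modulo their common kernel $Z$. By higher rank, $Z$ has codimension at least two.

Let $y_L=x+e^{-L}w$, where $x$ has law $m_{i-1}$ and $w$ is an independent standard Gaussian vector in the Lie algebra of $T_i$. Fix $u$, and let $\nu_L$ be the law of the image of $e^{-L}[Lu]\cdot w$ in $T_i/T_{i-1}$. The law of $[Lu]\cdot y_L$ is the convolution of $m$ with the $T_{i-1}$-invariant lift of $\nu_L$ to $T_i$. Lifting and convolving do not increase $\bar d$, if $T_i/T_{i-1}$ has the quotient metric.

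If $u$ is interior to $K$, then $\nu_L$ is exponentially close to the point mass at $0$. If $u\notin K$, choose $\chi\in\Sigma$ with $\chi(u)>1$. The linear map $w\mapsto e^{-L}[Lu]\cdot w$ expands the Lyapunov space $V_\chi$ of the quotient by an exponentially large factor. By Lemma \ref{L-equidistribution}(1) with $W=V_\chi$, the measure $\nu_L$ is exponentially close to Haar measure. This proves convex specification.

Finally, let $B$ be the matrix of a hyperbolic element, and let $j=\lfloor L/2\rfloor$. The fixed points of $B^L$ are the images of the rational points $(B^{L-j}-B^{-j})^{-1}\Z^d$. The matrix $(B^{L-j}-B^{-j})^{-1}$ has exponentially small norm, which gives the required density.
\end{proof}

\section{Higher rank is sufficient}

In this section we prove Theorems \ref{T-shift} and \ref{T-torus}. Call a cocycle \emph{subexponential} if for every $\varepsilon>0$ there is $C_\varepsilon$ with $\|c(a,x)\|\leq C_\varepsilon e^{\varepsilon|a|}$ for all $a$ and $x$. The inverses $c(a,x)^{-1}=c(-a,a\cdot x)$ then satisfy the same bound. The next result needs no assumption on $2$-forms.

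\begin{prop}\label{P-splitting}
Let $c$ be a H\"older cocycle with values in $\GL_n(\R)$ over one of the $\Z^k$-actions in Lemmas \ref{L-shift} and \ref{L-torus}. There is an invariant H\"older splitting $\R^n=\bigoplus_\lambda E_\lambda(x)$, indexed by linear functionals, with projections $\pi_\lambda(x)$, such that
$$\tilde c(a,x)=\sum_\lambda e^{-\lambda(a)}c(a,x)\pi_\lambda(x)$$
is a subexponential H\"older cocycle.
\end{prop}

\begin{proof}
By Section 3, all ergodic measures have the same spectrum $\{\lambda_1,\dots,\lambda_n\}$. Choose $a\in\Z^k$ with many periodic points, at which distinct functionals of the spectrum take distinct values. This only requires avoiding finitely many hyperplanes. Order the spectrum so that $\lambda_1(a)\geq\dots\geq\lambda_n(a)$.

Fix $j$. Put $f_L(x)=\log\|\wedge^jc(La,x)\|$ and $t=\lambda_1(a)+\dots+\lambda_j(a)$. Lemma \ref{L-upper}, applied to $\wedge^jc$, gives $\max f_L\leq tL+o(L)$.

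For the lower bound, fix an integer $M\geq2$ with $\beta\gamma M>\kappa|a|$, where $\gamma$ is the density exponent of the periodic points. Given $x$ and a large $L$, choose a point $p$ with finite orbit, fixed by $MLa$, such that $d(x,p)\leq e^{-\gamma ML}$. The orbit of $p$ carries an ergodic measure, so the spectral radius of $\wedge^jc(MLa,p)$ is $e^{tML}$. Hence
$$f_L(p)\geq f_{ML}(p)-\max f_{(M-1)L}\geq tL-o(L).$$
By \eqref{E-basic}, $f_L(x)-f_L(p)\to0$ uniformly. So $f_L/L\to t$ uniformly. It follows that the $j$-th singular value of $c(La,x)$ is $\exp(L\lambda_j(a)+o(L))$, uniformly in $x$.

Bochi and Gourmelon \cite[Theorem A]{BG} proved that a continuous linear cocycle over a homeomorphism of a compact space has a dominated splitting of index $j$ whenever the ratio of its $(j+1)$-st and $j$-th singular values decays uniformly exponentially. Apply this at each $j$ with $\lambda_j(a)>\lambda_{j+1}(a)$. We obtain a continuous dominated splitting $\bigoplus E_\lambda$ for $a$, in which $\dim E_\lambda$ is the multiplicity of $\lambda$.

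Dominated splittings with given dimensions are unique and $\Z^k$ is abelian, so this one is $\Z^k$-invariant. It is H\"older by Remark \ref{R-Holder}, since its slow and fast bundles are exponential limits of singular subspaces of $c(\pm La,x)$. For each ergodic measure, $E_\lambda=O_\lambda$ almost everywhere, because both splittings are ordered by growth under $a$ and have the same dimensions. Now apply Lemma \ref{L-upper} to $E_\lambda$, for the standard generators of $\Z^k$ and their inverses. This gives $\|c(s,x)|_{E_\lambda(x)}\|\leq C_\varepsilon e^{\lambda(s)+\varepsilon|s|}$ for all $s\in\Z^k$.
\end{proof}

\begin{remark}\label{R-reduction}
If a continuous map $b$ conjugates $\tilde c$ to a homomorphism, then each $b(x)^{-1}\pi_\lambda(x)b(x)$ is constant by Lemma \ref{L-mixing}(1). So $b$ also conjugates $c$ to a homomorphism. The same holds after passing to a finite cover of the torus. When constructing $b$ we may therefore assume that $c$ is subexponential.
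\end{remark}

Let $c$ be subexponential, and put $P_a(y,x)=c(a,y)^{-1}c(a,x)$. For fixed $s\in\Z^k$ and $\varepsilon>0$, the cocycle identity gives
\begin{equation}\label{E-step}
\|P_{a+s}(y,x)-P_a(y,x)\|\leq Ce^{\varepsilon|a|}d(a\cdot x,a\cdot y)^\beta.
\end{equation}
Thus the \emph{holonomy} $h_a(y,x)=\lim_LP_{La}(y,x)$ exists whenever $d(La\cdot x,La\cdot y)$ decays exponentially. It satisfies
\begin{equation}\label{E-holonomy}
h_a(z,y)h_a(y,x)=h_a(z,x),\qquad h_a(s\cdot y,s\cdot x)=c(s,y)h_a(y,x)c(s,x)^{-1}.
\end{equation}
The second identity follows from \eqref{E-step} and $P_a(s\cdot y,s\cdot x)=c(s,y)P_{a+s}(y,x)c(s,x)^{-1}$. By Remark \ref{R-Holder}, $h_a$ is H\"older on any set of pairs where the decay is uniform.

\begin{proof}[Proof of Theorem \ref{T-shift}]
We first untwist the restriction of $c$ to $\Z^2$, which we may assume to be subexponential. Let $\bar x$ be a constant configuration and $e=(1,0)$. Given $x$, define $x'$ by $x'\langle a\rangle=x\langle a\rangle$ if the first coordinate of $a$ is negative, and $x'\langle a\rangle=\bar x\langle a\rangle$ otherwise. By \eqref{E-shift},
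$$b(x)=h_e(x,x')\,h_{-e}(x',\bar x)$$
defines a H\"older map $A^G\to\GL_n(\R)$.

If two points differ in only finitely many coordinates, the right side of \eqref{E-step} is summable over $a\in\Z^2$. The complement of a square in $\Z^2$ is connected, so for such a pair $P_a$ has a limit as $a\to\infty$. In particular $h_e=h_{-e}$ on such pairs. Hence $b(x)=h_e(x,\bar x)$ whenever $x$ differs from $\bar x$ in finitely many coordinates. For these $x$, \eqref{E-holonomy} gives
$$b(s\cdot x)=c(s,x)b(x)c(s,\bar x)^{-1}\qquad(s\in\Z^2).$$
By density this holds for all $x$.

Return to the original cocycle on $G$, and put $c'(g,x)=b(gx)^{-1}c(g,x)b(x)$. The elements $g$ for which $c'(g,\cdot)$ is constant form a subgroup $G_1\geq\Z^2$, on which $c'$ is a homomorphism $\rho$. For $g\in G$ and $s\in g^{-1}G_1g\cap G_1$ we have
$$c'(g,sx)=\rho(gsg^{-1})c'(g,x)\rho(s)^{-1}.$$
If this intersection is infinite, Lemma \ref{L-mixing}(1), applied to the uniform Bernoulli measure, shows that $g\in G_1$. By wq-normality, $G_1=G$.
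\end{proof}

\begin{proof}[Proof of Theorem \ref{T-torus} in the H\"older case]
Assume that $c$ is subexponential. For $w\in V_\chi$, the holonomy $h_a(x+w,x)$ is defined whenever $\chi(a)<0$. It does not depend on $a$: given two choices $a$ and $a'$, sum \eqref{E-step} along the points $ia+(L-i)a'$. Define maps of $\T^d\times\R^n$ by
$$T(w)(x,v)=(x+w,h_a(x+w,x)v),\qquad\hat s(x,v)=(s\cdot x,c(s,x)v).$$
By \eqref{E-holonomy}, $T$ is an action of each $V_\chi$, and $\hat sT(w)\hat s^{-1}=T(s\cdot w)$. If $\chi$ and $\psi$ are not negatively proportional, some $a$ contracts both $V_\chi$ and $V_\psi$, so $T(V_\chi)$ commutes with $T(V_\psi)$.

For a general $w=\sum w_\chi\in\R^d$, put $T(w)=\prod T(w_\chi)$, in a fixed order. An element of $\Z^k$ of size $O(\log(2+|w|))$ brings $w_\chi$ into the unit ball. So for each $\varepsilon>0$, the norm of $T(w)$ on every fibre satisfies
\begin{equation}\label{E-subpolynomial}
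\|T(w)^{\pm1}\|\leq C_\varepsilon(1+|w|)^\varepsilon.
\end{equation}
Let $\cG$ be the group generated by all $T(w)$. We first show that its commutators are central, and then that they are trivial.

Fix $\chi$. Let $\cA$ be the space of continuous maps $\T^d\to M_n(\R)$ which, acting fibrewise, commute with $T(V_\psi)$ for all $\psi\notin\R\chi$. Give it the supremum norm. An element of $\cA$ that vanishes at $0$ vanishes on the dense image of $W_\chi$, so $\cA$ is finite-dimensional.

For $\psi\in\R\chi$, conjugation by $T(V_\psi)$ preserves $\cA$. It defines a continuous representation of $V_\psi$, which has the form $\exp\circ\,\tau$ for a linear map $\tau:V_\psi\to{\rm End}(\cA)$. Conjugation by $\hat a$ also preserves $\cA$, has subexponential norm, and carries $\tau(w)$ to $\tau(a\cdot w)$. Hence $\|\tau(w)\|\leq C_\varepsilon e^{\varepsilon|a|}|a\cdot w|$ for all $a$, which forces $\tau=0$. So $\cA$ commutes with $\cG$. If $\psi$ is negatively proportional to $\chi$, the commutators of $T(V_\chi)$ with $T(V_\psi)$ lie in $\cA$. Therefore $\cG$ is abelian modulo its centre.

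It follows that $(w,w')\mapsto[T(w),T(w')]$ is a continuous alternating map from $\R^d\times\R^d$ to the centre of $\cG$, multiplicative in each variable. Its values cover the identity of $\T^d$. Let $\Omega(w,w')\in\GL_n(\R)$ be the value on the fibre over $0$. These matrices commute. By \eqref{E-subpolynomial}, the powers $\Omega(w,w')^j=\Omega(jw,w')$, $j\in\Z$, grow sublinearly, so the matrices are diagonalizable over $\C$ with eigenvalues of modulus one. Their joint eigenvalues thus have the form $\exp(2\pi i\theta(w,w'))$, for finitely many real alternating bilinear forms $\theta$.

Since $\Omega(a\cdot w,a\cdot w')=c(a,0)\Omega(w,w')c(a,0)^{-1}$, the group $\Z^k$ permutes these forms. By hypothesis they are all zero, and $\Omega\equiv I$. The commutators are central and $\cG$ acts transitively on $\T^d$, so they are trivial on every fibre. Hence $T$ is an action of $\R^d$.

Define $b_0:\R^d\to\GL_n(\R)$ by $T(w)(0,v)=(w\bmod\Z^d,b_0(w)v)$, and put $\rho(a)=c(a,0)$. The map $b_0$ is locally H\"older, and
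$$b_0(a\cdot w)=c(a,w)b_0(w)\rho(a)^{-1},\qquad b_0(w+z)=b_0(w)b_0(z)\quad(z\in\Z^d).$$
By \eqref{E-subpolynomial}, the representation $b_0|_{\Z^d}$ is a sum of unitary characters over $\C$. By the first identity, $\Z^k$ permutes these characters. Periodic points of a hyperbolic automorphism of the dual torus have finite order, so $b_0$ is trivial on $N\Z^d$ for some $N\geq1$. The map $b(x)=b_0(Nx)$ is the required transfer map.
\end{proof}

For smoothness we use the directions in $\ker\chi$, an idea that goes back to Katok and Spatzier. The same lemma will be used in Section 6.

\begin{lem}\label{L-wall}
Consider a higher rank Anosov action on $\T^d$ by automorphisms, and a Lyapunov space $V_\chi$. Let $\sigma$ be a representation of $\Z^k$ on a finite-dimensional real space $U$, and let $t>0$. Suppose that $F:\T^d\times V_\chi\to U$ is bounded and H\"older in $x$, uniformly for $|w|\leq1$. Suppose also that for each fixed $a\in\Z^k$,
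$$F(a\cdot x,a\cdot w)=\sigma(a)F(x,w)+O(|w|^t)$$
uniformly in $x$ as $w\to0$. Then $F(x,w)=F(0,w)+O(|w|^{t'})$ uniformly in $x$, for every $t'<t$.
\end{lem}

\begin{proof}
Choose $u\in\ker\chi$ with $\psi(u)\neq0$ for all Lyapunov functionals $\psi\notin\R\chi$ of the torus. Put $a_j=[ju]$ for $j\in\Z$. The steps $a_{j+1}-a_j$ lie in a finite set, and the norm of $a_j$ on $V_\chi$ grows at most polynomially in $|j|$. We may assume that $U$ is a single Lyapunov space of $\sigma$, with functional $\mu$. If $j\mu(u)\geq0$ and $|j|=O(\log(1/|w|))$, telescoping gives
\begin{equation}\label{E-wall}
F(x,w)=\sigma(a_j)^{-1}F(a_j\cdot x,a_j\cdot w)+O(|w|^{t'}).
\end{equation}
Indeed, the norms of the intermediate operators $\sigma(a_i)^{-1}$ are at most polynomial in $|j|$.

If $\mu(u)\neq0$, take $|j|$ to be a large multiple of $\log(1/|w|)$. The first term on the right is then $O(|w|^{t})$, and we are done.

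If $\mu(u)=0$, both signs of $j$ are allowed. Fix $M>0$, and let $v\in V_\psi$ with $\psi\notin\R\chi$ and $|v|=O(|w|^{-M})$. Choose $j$ with $j\psi(u)<0$ and $|j|$ a large multiple of $\log(1/|w|)$, so that $|a_j\cdot v|$ is at most a high power of $|w|$. Then \eqref{E-wall} and the H\"older condition give $F(x+v,w)=F(x,w)+O(|w|^{t'})$. Adding components, we get the same for all $v\in W_\chi$ with $|v|\leq|w|^{-M}$. By Lemma \ref{L-equidistribution}(2) these vectors are $|w|^{\gamma M}$-dense in $\T^d$. For large $M$, the H\"older condition finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-torus} in the smooth case]
Replacing $c(a,x)$ by $c(a,Nx)$, we have $b(a\cdot x)=c(a,x)b(x)\rho(a)^{-1}$ with $c$ smooth and $b$ H\"older. Choose a smooth matrix function $q$ with $\int qb\,dx=I$. To obtain one, take a smooth $q_0$ uniformly close to $b^{-1}$ and put $q=(\int q_0b\,dx)^{-1}q_0$.

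Write $\Delta_wf(x)=f(x+w)-f(x)$, and fix $\chi$. We claim that for every non-integer $s>0$ and every integer $j\geq0$,
\begin{equation}\label{E-differences}
\|\Delta_w^jb\|_\infty=O(|w|^{\min(s,j)})\qquad(w\in V_\chi,\ w\to0).
\end{equation}
By Marchaud's inequality \cite[Chapter 2]{DL}, applied on lines, it suffices to check this for a single $j>s$. It holds for small $s$. Assume that it holds for $s$, fix an integer $j>s+1$, and put $F(x,w)=b(x)^{-1}\Delta^j_wb(x)$. In the Leibniz formula
$$\Delta_w^j(c(a,\cdot)b)(x)=\sum_{i=0}^j\binom ji\Delta_w^ic(a,\cdot)(x)\,\Delta_w^{j-i}b(x+iw),$$
the terms with $i\geq1$ are $O(|w|^{s+1})$. Hence
$$F(a\cdot x,a\cdot w)=\rho(a)F(x,w)\rho(a)^{-1}+O(|w|^{s+1}).$$
Lemma \ref{L-wall} gives $\Delta_w^jb(x)=b(x)F(0,w)+O(|w|^{s'})$ for every $s'<s+1$. Multiply by $q$ and integrate:
$$F(0,w)=\int(\Delta_{-w}^jq)\,b\,dx+O(|w|^{s'})=O(|w|^{s'}).$$
So \eqref{E-differences} holds for every non-integer $s'<s+1$, and the claim follows by iteration.

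For a non-zero integral form $\xi$, choose $\chi$ and $w\in V_\chi$ with $\xi(w)=\frac12$ and $|w|=O(1/|\xi|)$. The Fourier coefficient of $\Delta_w^jb$ at $\xi$ is $(-2)^j\hat b(\xi)$. By \eqref{E-differences}, $\hat b(\xi)=O(|\xi|^{-s})$ for every $s$. Thus $b$ is $C^\infty$.
\end{proof}

\subsection{Examples}

\begin{example}
A subgroup $\Z^2\leq G$ is wq-normal if $G$ can be reached from it by repeatedly adjoining elements that commute with an element of infinite order already obtained. So Theorem \ref{T-shift} applies to the following groups.
\begin{enumerate}
\item Products of two finitely generated groups, each of which has an undistorted infinite cyclic subgroup.
\item Right-angled Artin groups whose defining graph is connected and has an edge. These are exactly the one-ended ones.
\item Mapping class groups of closed orientable surfaces of genus at least two. Here we start from two Dehn twists about disjoint, non-isotopic, non-separating curves. They generate an undistorted subgroup by \cite{FLM}.
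\end{enumerate}
\end{example}

\begin{example}\label{E-torus}
A virtually invariant $2$-form can only pair $V_\chi$ with $V_{-\chi}$. So Theorem \ref{T-torus} applies to every higher rank Anosov action in which no two Lyapunov functionals are opposite. This includes the totally non-symplectic actions, in which no two are negatively proportional. In particular it includes the Cartan actions of $\Z^{d-1}$ on $\T^d$ for $d\geq3$.

To see that the finite cover is needed, suppose that all matrices of the action are congruent to $I$ modulo $2$, and let $\xi\neq0$ be an integral form. Then $c(a,x)=\exp(\pi i\,\xi(a\cdot x-x))$ is a well-defined circle-valued cocycle. For hyperbolic $a$, the homotopy class of $c(a,\cdot)$ is $\frac12(\xi\circ a-\xi)$. A continuous transfer map would therefore have class $\xi/2$, which is impossible when $\xi$ is primitive.
\end{example}

\section{The condition on $2$-forms cannot be dropped}

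An invariant $2$-form gives the familiar Heisenberg extension of a toral action. This is an action on a non-trivial line bundle, so it is not given by a continuous cocycle. We add four such bundles so that their Chern classes cancel.

\begin{proof}[Proof of Theorem \ref{T-symplectic}]
Let $\cO=\Z[\sqrt2]$, with conjugation $t\mapsto t'$. The two real embeddings make $\cO^2$ a lattice in $\R^2\oplus\R^2$. Let $\T^4$ be the quotient, on which ${\rm SL}_2(\cO)$ acts.

Put $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The ring $\cO[B]$ is an order in the totally real field $\Q(\sqrt2,\sqrt5)$. By Dirichlet's theorem, its units of determinant one form a group of rank $3-1=2$. Choose a subgroup $\Z^2$ of finite index in it. This subgroup contains a power of $B$, so its action is Anosov. It is not contained in a quadratic subfield, so the action is irreducible over $\Q$ and has higher rank.

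Let $\omega^1$ and $\omega^2$ be the area forms of the two planes. For $t\in\cO$, the form $\omega_t=t\omega^1+t'\omega^2$ is invariant. It is integral on the lattice, since $\omega_t(z_1,z_2)={\rm Tr}(t\det(z_1,z_2))$. Let $\mathcal L_t$ be the quotient of $\R^4\times\C$ by the lattice action
$$z\cdot(x,\zeta)=(x+z,e^{2\pi i\omega_t(z,x)}\zeta).$$
This is a Hermitian line bundle over $\T^4$ with first Chern class $2\omega_t$, up to a sign convention. The maps $(x,\zeta)\mapsto(a\cdot x,\zeta)$ descend to a smooth unitary action of $\Z^2$ on it.

Let $\eta=1+\sqrt2$ and $E=\mathcal L_1\oplus\mathcal L_{-1}\oplus\mathcal L_\eta\oplus\mathcal L_{-\eta}$. We have $\omega_t\wedge\omega_t=2tt'\,\omega^1\wedge\omega^2$ and $\eta\eta'=-1$. So the total Chern class of $E$ is
$$(1-4\,\omega_1\wedge\omega_1)(1-4\,\omega_\eta\wedge\omega_\eta)=1.$$
A complex vector bundle over a $4$-manifold with $c_1=c_2=0$ is trivial. In a smooth unitary trivialization of $E$, the action is given by a smooth cocycle $c$ with values in ${\rm U}(4)$.

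Let $p(x)$ be the orthogonal projection onto the fibre of $\mathcal L_1$. Suppose that $c(a,Nx)=b(a\cdot x)\rho(a)b(x)^{-1}$ with $b$ continuous. Then $b(x)^{-1}p(Nx)b(x)$ is constant by Lemma \ref{L-mixing}(1). So the pull-back of $\mathcal L_1$ under $x\mapsto Nx$ is trivial. But its Chern class is $\pm2N^2\omega_1\neq0$.
\end{proof}

\section{Global rigidity}

\begin{proof}[Proof of Corollary \ref{C-global}]
Write the given action as $a\mapsto f_a$. By the Franks--Manning theorem, its Anosov element is conjugate to a hyperbolic automorphism by a homeomorphism homotopic to the identity, and this homeomorphism and its inverse are H\"older \cite[Chapters 18 and 19]{KH}. Homeomorphisms commuting with a hyperbolic automorphism are affine \cite{Wa}, so the whole action becomes affine. It remains to prove that the conjugacy is a $C^{1+\beta'}$ diffeomorphism.

The action permutes the finitely many fixed points of the Anosov element. Passing to a subgroup of finite index, which preserves the hypotheses, we may assume that the affine action is linear. On $\R^d$ we then have
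$$g(a\cdot x)=f_a(g(x)),\qquad g(x)=x+p(x),$$
for suitable lifts of the $f_a$, where $p$ is periodic and H\"older.

The cocycle $c(a,x)=Df_a(g(x))$ is H\"older. By Theorem \ref{T-torus}, $c(a,x)=b(a\cdot x)\rho(a)b(x)^{-1}$ for a H\"older map $b$ on some torus $\R^d/N\Z^d$. We work on this torus with its normalized Haar measure. As before, choose a smooth $q$ with $\int qb\,dx=I$.

Fix $\chi$, and suppose that $\|\Delta_wg\|_\infty=O(|w|^s)$ for $w\in V_\chi$. This is true for some $s\in(0,1]$. Put $F(x,w)=b(x)^{-1}\Delta_wg(x)$. Taylor's formula for $f_a$ gives
$$F(a\cdot x,a\cdot w)=\rho(a)F(x,w)+O(|w|^{s(1+\beta)}).$$
Let $s'=s(1+\beta/2)$. By Lemma \ref{L-wall}, $\Delta_wg(x)=b(x)F(0,w)+O(|w|^{s'})$. Multiplying by $q$ and integrating gives
$$F(0,w)=\int\big(qw+(\Delta_{-w}q)p\big)\,dx+O(|w|^{s'})=Mw+O(|w|^{s'}),$$
where $Mw=\int(qw-(\partial_wq)p)\,dx$ is linear in $w\in\R^d$. Therefore
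$$\Delta_wg(x)=b(x)Mw+O(|w|^{s'})\qquad(w\in V_\chi).$$
If $s'\leq1$, repeat the argument with $s'$ in place of $s$. After finitely many steps $s'>1$.

Thus $g$ has the continuous directional derivatives $b(x)Mw$ along every $V_\chi$. So $g$ is $C^1$, with H\"older derivative $Dg=bM$. If $M$ were singular, every point would be critical, contradicting Sard's theorem and the surjectivity of $g$. Hence $Dg$ is everywhere invertible, and $g$ is a $C^{1+\beta'}$ diffeomorphism.
\end{proof}

\end{document}
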